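\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{organization}{Organization}
\newtheorem*{restateA}{Theorem \ref{thm:closed}}
\newtheorem*{restateB}{Theorem \ref{thm:knots}}
\newtheorem*{restateC}{Theorem \ref{thm:lspace}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\red}{HF_{\mathrm{red}}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\s}{\mathfrak s}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\title{Floer homology of cyclic branched covers and periodic L-space knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

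\begin{document}

\begin{abstract}
We prove a Smith inequality for the Heegaard Floer homology of rational homology spheres that holds for cyclic covers of any prime degree, branched along any link. We also prove a rank inequality for knot Floer homology in cyclic branched covers of prime power degree. As an application, the Alexander polynomial of a periodic or freely periodic L-space knot is a product of cyclotomic polynomials.
\end{abstract}

\maketitle

\section{Introduction}

When $\Z/p$ acts on a finite complex, the mod $p$ homology of the fixed set is no larger than that of the complex. Over the last fifteen years, this inequality of Smith has acquired several counterparts in Floer theory, in which a 3-manifold with a symmetry is compared with its quotient.

The results for involutions come from the localization theorem of Seidel and Smith \cite{SS}. Hendricks showed that the rank of knot Floer homology does not decrease when a knot is lifted to its double branched cover \cite{Hen1}, and she obtained related inequalities for knots of period two \cite{Hen2}. Large extended the localization theorem \cite{Large}. Using his work, Hendricks, Lidman, and Lipshitz proved that the rank of $\HF$ does not decrease under a double cover of a closed 3-manifold branched along a null-homologous link \cite{HLL}.

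For an arbitrary prime, Lidman and Manolescu used Seiberg--Witten theory to treat \emph{unbranched} covers of rational homology spheres \cite{LM}. For branched covers of odd degree, there are rank inequalities among Seifert fibered homology spheres, due to Karakurt and Lidman \cite{KL} and to Baraglia and Hekmati \cite{BH}. To our knowledge, the general problem has remained open for every odd prime.

We solve this problem for rational homology spheres. Throughout, $p$ is a prime, $\F_p$ is the field with $p$ elements, and group actions are smooth, effective, and orientation preserving.

\begin{theorem}\label{thm:closed}
Let $\Z/p$ act on a rational homology sphere $Y$, with quotient $\ol Y$ and with fixed set consisting of $k\geq 0$ circles. Then
\begin{align*}
\dim \HF(Y;\F_p)&\geq p^{k-1}\dim\HF(\ol Y;\F_p),\\
\dim \red(Y;\F_p)&\geq p^{k-1}\dim\red(\ol Y;\F_p).
\end{align*}
\end{theorem}

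There is no hypothesis on the homology classes of the fixed circles. The constant in the first inequality is best possible for every $p$ and $k$. For $k=0$, this is seen from the cover $S^3\to L(p,1)$. For $k\geq1$, it is seen from the cover of $S^3$ branched along a connected sum of $k-1$ Hopf links, which is a connected sum of $k-1$ lens spaces of order $p$.

Write $\Sigma_n(L)$ for the $n$-fold cyclic branched cover of an oriented link $L\subset S^3$.

\begin{corollary}\label{cor:quotients}
The quotient of an $\F_p$-L-space by any action of a finite $p$-group is an $\F_p$-L-space. In particular, if $\Sigma_n(L)$ is an $\F_p$-L-space and $n/d$ is a power of $p$, then $\Sigma_d(L)$ is an $\F_p$-L-space.
\end{corollary}

For the next theorem, let $K\subset S^3$ be a knot and let $q$ be a power of $p$. Then $\Sigma_q(K)$ is a rational homology sphere, and exactly one of its $\Spinc$ structures is invariant under the deck group (see Subsection \ref{sub:alexander}). We call it $\s_0$, and we write $\wt K$ for the preimage of $K$.

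\begin{theorem}\label{thm:knots}
For every knot $K\subset S^3$ and every power $q$ of $p$,
$$\dim\HFK(\Sigma_q(K),\wt K,\s_0;\F_p)\geq\dim\HFK(S^3,K;\F_p).$$
\end{theorem}

The case $q=2$ is due to Hendricks \cite{Hen1}.

Our application concerns symmetries of L-space knots. Boyle and Rouse conjectured that an L-space knot with a period or a free period is an iterated torus knot \cite{BR}. As evidence, they showed by computer that the Alexander polynomial of a freely periodic L-space knot of genus at most $16$ is a product of cyclotomic polynomials. We obtain this conclusion in every genus and for both kinds of symmetry.

\begin{theorem}\label{thm:lspace}
Let $K\subset S^3$ be an L-space knot that has period $p$ or free period $p$, and let $\ol K$ be the quotient knot.
\begin{itemize}
\item If the symmetry is a period whose axis links $K$ exactly $\ell$ times, then $\ol K$ is an $\F_p$-L-space knot and $\Delta_K(t)=\Delta_{\ol K}(t^p)\,\Delta_{T(p,\ell)}(t)$.
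\item If the symmetry is free, then $\Delta_K(t)=\Delta_{\ol K}(t)$.
\end{itemize}
In both cases, $\Delta_K(t)$ is a product of cyclotomic polynomials.
\end{theorem}

Here $T(p,\ell)$ is a torus knot. A period or free period of composite order has a power of prime order, so the last assertion holds for all orders.

\begin{corollary}\label{cor:symmetry}
Let $K$ be a hyperbolic L-space knot whose Alexander polynomial is not a product of cyclotomic polynomials. Then the symmetry group of $K$ is trivial, or it has order two and is generated by a strong inversion.
\end{corollary}

Our use of quotients of surgeries on symmetric knots follows Meier's study of Seifert fibered surgery on pretzel knots \cite{Meier}. Following Montesinos and Miyazaki--Motegi \cite{MM}, Meier uses a symmetry to present a surgered manifold as a branched cover. He then removes a twist region, regards the cover as one of a family of Dehn fillings, and uses the fact that only boundedly many members of the family can behave exceptionally.

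We also use a family of Dehn fillings, obtained by removing a component of the branch locus. Refilling it along any longitude eliminates the branching there. As the longitude is twisted, all but boundedly many $\Spinc$ structures on the filling carry a copy of the Floer homology of the original manifold. The inequality of Lidman and Manolescu therefore applies to a family of fillings, and Theorem \ref{thm:closed} is read off from the leading term. Theorem \ref{thm:knots} is extracted from the exceptional $\Spinc$ structures. All of the gauge theory we need is contained in \cite{LM}.

\begin{organization}
Section \ref{sec:prelim} collects the results that we quote. Theorem \ref{thm:closed} is proved in Section \ref{sec:closed}, Theorem \ref{thm:knots} in Section \ref{sec:knots}, and Theorem \ref{thm:lspace} in Section \ref{sec:lspace}. Each corollary is proved in the same section as the theorem from which it follows.
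\end{organization}

\subsection{A word on coefficients}

Let $\F$ be a field. A rational homology sphere $Y$ is an \emph{$\F$-L-space} if $\red(Y;\F)=0$, or equivalently if $\dim\HF(Y;\F)=|H_1(Y)|$. A knot in $S^3$ is an \emph{$\F$-L-space knot} if all of its sufficiently large integral surgeries are $\F$-L-spaces. This definition includes the unknot.

When no field is mentioned, an \emph{L-space knot} has a positive surgery $Y$ for which $\HF(Y;\Z)$ is free of rank $|H_1(Y)|$. By the surgery exact triangle, such a knot is an $\F$-L-space knot for every $\F$. The common definition using $\F_2$ gives the same class of knots; see \cite[Section 4.1]{BGH}.

\subsection{Open questions}

For $p=2$, the results of \cite{HLL} and \cite{Hen1} contain information that ours do not: the former allow $b_1(Y)>0$, and the latter respect the Alexander grading. We do not obtain either refinement.

\begin{question}
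For odd $p$, is there an inequality like Theorem \ref{thm:closed} when $b_1(Y)>0$? Does Theorem \ref{thm:knots} hold in each Alexander grading?
\end{question}

We also do not prove the full conjecture of Boyle and Rouse. Theorem \ref{thm:lspace} reduces it to knots whose Alexander polynomials are products of cyclotomic polynomials. Some hyperbolic L-space knots are of this kind, such as the knot $o9\_30634$ studied in \cite{BK}.

\begin{question}
Can a hyperbolic L-space knot whose Alexander polynomial is a product of cyclotomic polynomials have a period or a free period?
\end{question}

\section{Preliminaries}\label{sec:prelim}

\subsection{Dehn filling with a symmetry}

All 3-manifolds are connected and oriented. If $\Z/p$ acts on a closed 3-manifold $Y$, then its fixed set is a link, possibly empty. The quotient $\ol Y$ is again a closed oriented 3-manifold. If $Y$ is a rational homology sphere, then so is $\ol Y$, by the transfer.

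Given a knot $J\subset Y$ with meridian $\mu$ and a chosen longitude $\lambda$, we write $Y_m(J)$ for the filling of the exterior of $J$ along $m\mu+\lambda$. For null-homologous knots, $\lambda$ will be the Seifert longitude unless another is specified.

\begin{lemma}\label{lem:extend}
Let $\Z/p$ act on a compact 3-manifold $M$, and suppose that it acts by translations on a torus $T\subset\partial M$. Let $\alpha$ be a slope on $T$, and let $\ol\alpha$ be the slope of its image in the quotient $\ol M$. Then the action extends to $M(\alpha)$, with quotient $\ol M(\ol\alpha)$. If the action does not preserve a straight curve of slope $\alpha$, then the extension is free on the filling solid torus.
\end{lemma}

\begin{proof}
Identify $T$ linearly with $\partial D^2\times S^1$ so that $\alpha=\partial D^2\times\{1\}$. A generator acts by $(z,w)\mapsto(\omega z,\omega'w)$ for some $p$-th roots of unity $\omega$ and $\omega'$. The same formula defines an action on $D^2\times S^1$, whose quotient is a solid torus with meridian $\ol\alpha$. This action is free when $\omega'\neq1$.
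\end{proof}

\subsection{Unbranched covers}

Fix a field $\F$, and let $\mathcal T=\F[U,U^{-1}]/U\F[U]$. Suppose that $H$ is the direct sum of finitely many copies of $\mathcal T$ and a finite-dimensional $\F[U]$-module on which $U$ is nilpotent. Put
$$h(H)=\dim\ker U+\dim\operatorname{coker}U,\qquad r(H)=\dim H/U^NH\quad(N\gg0).$$
Both quantities are additive under direct sums. For a rational homology sphere $Y$, write $h(Y)$ and $r(Y)$ for their values on $HF^+(Y;\F)$. Then
$$h(Y)=\dim\HF(Y;\F)\qquad\text{and}\qquad r(Y)=\dim\red(Y;\F).$$

The following is due to Lidman and Manolescu \cite{LM}.

\begin{theorem}\label{thm:LM}
Let $\pi:Y\to\ol Y$ be a regular unbranched cover of rational homology spheres whose degree is a power of $p$. For every $\s\in\Spinc(\ol Y)$,
\begin{align*}
\dim\HF(\ol Y,\s;\F_p)&\leq\dim\HF(Y,\pi^*\s;\F_p),\\
\dim\red(\ol Y,\s;\F_p)&\leq\dim\red(Y,\pi^*\s;\F_p).
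\end{align*}
\end{theorem}

\subsection{Large surgeries}\label{sub:large}

We recall the surgery formula of Ozsv\'ath and Szab\'o \cite{OS11}. It is proved over $\Z$, and so holds over $\F$.

Let $J$ be an oriented knot in a rational homology sphere $Y$, with exterior $M$. The set $\mathfrak S$ of relative $\Spinc$ structures is an affine space over $H_1(M)$. There is a surjection $G:\mathfrak S\to\Spinc(Y)$ whose fibers are the orbits of $\mu$. There is also an Alexander grading $a:\mathfrak S\to\Q$, which is an affine map satisfying $a(\xi+\mu)=a(\xi)+1$.

Each $\xi\in\mathfrak S$ determines a doubly filtered complex $C_\xi$ over $\F[U,U^{-1}]$, with filtration indices $(i,j)$. Its underlying complex is $CF^\infty(Y,G(\xi))$, and replacing $\xi$ with $\xi+\mu$ shifts the second index by one. Put $A^+_\xi=C_\xi\{\max(i,j)\geq0\}$. Thus
$$A^+_{\xi+\mu}=C_\xi\{\max(i,j-1)\geq0\},\qquad \HFK(Y,J,\xi+n\mu)=H_*(C_\xi\{i=0,\ j=n\}).$$

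\begin{theorem}\label{thm:large}
With the notation above, the following hold.
\begin{enumerate}
\item[(a)] There are a number $b>0$ and a class $c\in H^2(Y)$ such that $H_*(A^+_\xi)$ is isomorphic to $HF^+(Y,G(\xi))$ if $a(\xi)\geq b$, and to $HF^+(Y,G(\xi)+c)$ if $a(\xi)\leq-b$.
\item[(b)] Fix a longitude $\lambda$, and write $\lambda=\kappa\mu$ in $H_1(M;\Q)$. For all sufficiently large $m$, there is an isomorphism of $\F[U]$-modules
$$HF^+(Y_m(J))\cong\bigoplus_{-(m+\kappa)/2\,<\,a(\xi)\,\leq\,(m+\kappa)/2}H_*(A^+_\xi).$$
The summands correspond to the $\Spinc$ structures on $Y_m(J)$.
\end{enumerate}
\end{theorem}

Part (a) says that the two natural maps from $A_\xi^+$ to $CF^+(Y)$ are isomorphisms at the respective ends. Part (b) is \cite[Theorem 4.1]{OS11}; the displayed range of $\xi$ also results from truncating the mapping cone of \cite[Theorem 6.1]{OS11}.

Suppose now that $H_1(M)\cong\Z$, and identify $\mathfrak S$ with $\Z$ so that $\mu$ acts by adding $d>0$. Let $\Delta_J$ be the Alexander polynomial of $M$. We always normalize it to be a polynomial with $\Delta_J(0)\neq0$ and $\Delta_J(1)=1$. By \cite[Section 3]{Ras07},
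\begin{equation}\label{eq:euler}
\sum_{\xi}\chi\big(\HFK(Y,J,\xi)\big)\,t^\xi\doteq\Delta_J(t)\,\frac{1-t^d}{1-t}.
\end{equation}
Here $\doteq$ denotes equality up to a factor $\pm t^n$, and $\chi$ is computed in the $\Z/2$-grading for which $HF^\infty(Y)$ is even.

\subsection{Null-homologous knots}\label{sub:null}

Let $J$ be null-homologous in the rational homology sphere $Y$, and let $\s\in\Spinc(Y)$. We use the two-variable form of the knot complex of \cite{OS04,Ras03}. This is a finitely generated free complex $C(J,\s)$ over $R=\F[x,y]$, with an Alexander grading in which $x$ has degree $-1$ and $y$ has degree $1$. The homology of $C(J,\s)/(x,y)$ is $\HFK(Y,J,\s)$. Connected sums of knots correspond to tensor products over $R$.

Let $\widehat A_i(J,\s)$ be the part of $C(J,\s)/(xy)$ in Alexander grading $i$. Up to homotopy, we may assume that $C(J,\s)$ has rank $\dim\HFK(Y,J,\s)$. Each generator then contributes one generator to $\widehat A_i(J,\s)$, so
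\begin{equation}\label{eq:upper}
\dim H_*\big(\widehat A_i(J,\s)\big)\leq\dim\HFK(Y,J,\s).
\end{equation}

The $\Spinc$ structures on $Y_m(J)$ are labeled by pairs $(\s,i)\in\Spinc(Y)\times\Z/m$. The structure $(\s,i)$ is the restriction of a structure $\mathfrak x$ on the surgery cobordism such that $\mathfrak x|_Y=\s$ and $c_1(\mathfrak x)$ evaluates to $2i-m$ modulo $2m$ on a capped Seifert surface. Three properties follow from this description.
\begin{itemize}
\item A diffeomorphism of $(Y,J)$ that preserves both orientations changes only the first coordinate.
\item The conjugate of $(\s,i)$ is $(\ol\s,-i)$.
\item Adding $PD[\mu]$ fixes $\s$ and changes $i$ by $\pm1$, where the sign depends only on conventions.
\end{itemize}
For fixed $i\in\Z$ and large $m$, the large surgery formula \cite{OS04,Ras03} reads
\begin{equation}\label{eq:largehat}
\HF\big(Y_m(J),(\s,i)\big)\cong H_*\big(\widehat A_i(J,\s)\big).
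\end{equation}

\subsection{Alexander polynomials and symmetries}\label{sub:alexander}

Let $K\subset S^3$ be a knot and let $q$ be a prime power. It is classical that $H_1(\Sigma_q(K))$ is finite. It is a quotient of the Alexander module of $K$, so $t-1$ acts on it bijectively, where $t$ generates the deck group. The action of $t$ on $\Spinc(\Sigma_q(K))$ is affine, and therefore has exactly one fixed point $\s_0$.

Suppose next that $\Z/p$ acts on $S^3$, preserves $K$, and acts freely on $K$. The action is a \emph{free period} if it has no fixed points. Otherwise it is a \emph{period}; its fixed set is then an unknotted circle called the axis, and the quotient is $S^3$ \cite{MB}. Let $\ol K$ be the image of $K$ in the quotient. The first part of the following theorem is due to Murasugi \cite{Mur} and the second to Hartley \cite{Har}.

\begin{theorem}\label{thm:MH}
With the notation above, the following hold.
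\begin{enumerate}
\item[(a)] For a period, the absolute linking number $\ell$ of $K$ with the axis is prime to $p$, the polynomial $\Delta_{\ol K}$ divides $\Delta_K$, and
$$\Delta_K(t)\doteq\Delta_{\ol K}(t)^p\,(1+t+\cdots+t^{\ell-1})^{p-1}\pmod p.$$
\item[(b)] For a free period, $\Delta_K(t^p)\doteq\prod_{\zeta^p=1}\Delta_{\ol K}(\zeta t)$.
\end{enumerate}
\end{theorem}

In both cases, the exterior $\ol M$ of $\ol K$ has $H_1(\ol M)\cong\Z$. This is clear for a period. For a free period, $\ol K$ has connected preimage, so it generates the first homology of the quotient. Hence $H^2(\ol M)\cong H_1(\ol M,\partial\ol M)=0$, and $H_1(\ol M)$ is torsion free of rank one.

\section{The case of closed manifolds}\label{sec:closed}

In this section $\F=\F_p$, and $f$ denotes either of the functions $h$ and $r$. Our goal takes the following form.

\begin{restateA}
If $\Z/p$ acts on a rational homology sphere $Y$ with $k$ fixed circles, then $f(Y)\geq p^{k-1}f(\ol Y)$.
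\end{restateA}

We need two lemmas. The first recovers $f(Y)$ from a family of fillings, and the second starts an induction on $k$.

\begin{lemma}\label{lem:growth}
Let $J$ be a knot in a rational homology sphere $Y$, equipped with any longitude. Then $f(Y_m(J))=m\,f(Y)+O(1)$ as $m\to+\infty$.
\end{lemma}

\begin{proof}
Apply $f$ to the direct sum in Theorem \ref{thm:large}(b). Only finitely many $\xi$ satisfy $|a(\xi)|<b$, and their contribution does not depend on $m$.

Fix $\s\in\Spinc(Y)$. The function $a$ maps $G^{-1}(\s)$ bijectively onto a coset of $\Z$ in $\Q$. Thus there are $m/2+O(1)$ elements $\xi\in G^{-1}(\s)$ with $b\leq a(\xi)\leq(m+\kappa)/2$. By Theorem \ref{thm:large}(a), each of them contributes $f(HF^+(Y,\s))$. Summing over $\s$, the terms with $a(\xi)\geq b$ contribute $(m/2)f(Y)+O(1)$.

The terms with $a(\xi)\leq-b$ contribute the same amount, because $\s\mapsto\s+c$ is a permutation of $\Spinc(Y)$.
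\end{proof}

\begin{lemma}\label{lem:free}
If $\Z/p$ acts freely on a rational homology sphere $Y$, then $f(\ol Y)\leq p\,f(Y)$.
\end{lemma}

\begin{proof}
The second cohomology of a rational homology sphere is naturally the group of homomorphisms from its fundamental group to $\Q/\Z$. The kernel of $\pi^*:H^2(\ol Y)\to H^2(Y)$ is therefore $\operatorname{Hom}(\Z/p,\Q/\Z)$, which has order $p$. It follows that $\pi^*:\Spinc(\ol Y)\to\Spinc(Y)$ is at most $p$-to-one. Now sum Theorem \ref{thm:LM} over $\Spinc(\ol Y)$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:closed}}

Lemma \ref{lem:free} is the case $k=0$. Let $k\geq1$, and assume that the theorem holds for all actions with $k-1$ fixed circles.

Choose a fixed circle $J\subset Y$, and let $\ol J\subset\ol Y$ be its image. There is an invariant neighborhood $S^1\times D^2$ of $J$ on which $\Z/p$ acts by rotating the $D^2$ factor. Put $\mu=\{1\}\times\partial D^2$ and $\lambda=S^1\times\{1\}$. The meridian $\mu$ covers the meridian $\ol\mu$ of $\ol J$ with degree $p$, while $\lambda$ maps homeomorphically to a longitude $\ol\lambda$. Hence
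$$\pi_*(m\mu+\lambda)=pm\,\ol\mu+\ol\lambda.$$

On the boundary torus, the action is by translations along $\mu$. A straight curve of slope $m\mu+\lambda$ meets each meridian once, so it is not preserved. By Lemma \ref{lem:extend}, the action extends to $Y_m(J)$, is free on the filling solid torus, and has quotient $\ol Y_{pm}(\ol J)$.

The extended action has $k-1$ fixed circles, and $Y_m(J)$ is a rational homology sphere when $m$ is large. The inductive hypothesis gives
$$f\big(Y_m(J)\big)\geq p^{k-2}f\big(\ol Y_{pm}(\ol J)\big).$$
Applying Lemma \ref{lem:growth} to both sides, we obtain
$$m\,f(Y)+O(1)\geq p^{k-2}\cdot pm\,f(\ol Y)+O(1).$$
Divide by $m$ and let $m\to+\infty$. The result is $f(Y)\geq p^{k-1}f(\ol Y)$. \qed

\begin{proof}[Proof of Corollary \ref{cor:quotients}]
Let a nontrivial finite $p$-group $\Gamma$ act on an $\F_p$-L-space $Y$, and choose a central subgroup $\Gamma_0$ of order $p$. Since $r(Y)=0$, Theorem \ref{thm:closed} gives $r(Y/\Gamma_0)=0$. The group $\Gamma/\Gamma_0$ acts on $Y/\Gamma_0$ with quotient $Y/\Gamma$, so the first assertion follows by induction on $|\Gamma|$. For the second, take $\Gamma$ to be the subgroup of order $n/d$ in the deck group of $\Sigma_n(L)$.
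\end{proof}

\section{The case of knots}\label{sec:knots}

We continue to take $\F=\F_p$, and we fix a power $q$ of $p$. The unique $\Spinc$ structure on $S^3$ is omitted from the notation.

\begin{restateB}
For every knot $K\subset S^3$, we have $\dim\HFK(\Sigma_q(K),\wt K,\s_0)\geq\dim\HFK(S^3,K)$.
\end{restateB}

Lemma \ref{lem:growth} discarded the finitely many terms that depend on the knot. We now compare those terms one at a time.

\begin{lemma}\label{lem:hooks}
For every knot $K\subset S^3$ and every $i\in\Z$,
$$\dim H_*\big(\widehat A_i(K)\big)\leq\dim H_*\big(\widehat A_i(\wt K,\s_0)\big).$$
\end{lemma}

\begin{proof}
Write $\Sigma=\Sigma_q(K)$, and let $m$ be large and odd. A Seifert surface for $K$ lifts to one for $\wt K$, and the meridian $\wt\mu$ of $\wt K$ covers the meridian $\mu$ of $K$ with degree $q$. Consequently, the cover of knot exteriors extends to a regular unbranched cover
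$$\pi:\Sigma_m(\wt K)\longrightarrow S^3_{qm}(K)$$
of degree $q$ between rational homology spheres. (In this proof, $\Sigma_m(\wt K)$ denotes $m$-surgery on $\wt K\subset\Sigma$.)

Let $\mathfrak t_i$ be the $\Spinc$ structure on $S^3_{qm}(K)$ labeled by $i$. We claim that $\pi^*\mathfrak t_i=(\s_0,i)$, and we use the three properties listed in Subsection \ref{sub:null}.

Write $\pi^*\mathfrak t_0=(\s,j)$. A pulled-back structure is invariant under the deck group, so $\s=\s_0$. Since $\mathfrak t_0$ is self-conjugate, so is its pullback, and $2j\equiv0\pmod m$. As $m$ is odd, $j=0$. Finally, the full preimage of $\mu$ is the single curve $\wt\mu$, so $\pi^*PD[\mu]=PD[\wt\mu]$. Adding multiples of these classes proves the claim.

The lemma now follows from Theorem \ref{thm:LM} and equation \eqref{eq:largehat}.
\end{proof}

The homology of $\widehat A_i(K)$ can be much smaller than $\HFK(S^3,K)$. We correct for this by adding a copy of the figure eight knot $E$.

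\begin{lemma}\label{lem:box}
For every knot $K\subset S^3$ and every $i\in\Z$,
$$\dim H_*\big(\widehat A_i(K\#E)\big)\geq2\dim\HFK(S^3,K,i).$$
\end{lemma}

\begin{proof}
The complex $C(E)$ is homotopy equivalent to $R\oplus B$, where $B$ is freely generated by $e_0,e_1,e_2,e_3$, with
$$\partial e_3=xe_1+ye_2,\qquad\partial e_1=ye_0,\qquad\partial e_2=-xe_0,\qquad\partial e_0=0,$$
and $e_0$ has Alexander grading zero. Thus $B$ is the Koszul resolution of $\F=R/(x,y)$.

Put $C=C(K)$. Since $C$ is free, tensoring it with the finite exact sequence $0\to R\to R^2\to R\to\F\to0$ preserves exactness. The resulting map $C\otimes_RB\to C/(x,y)$ is therefore a quasi-isomorphism of complexes of $R$-modules, and it preserves the Alexander grading.

Multiplication by $xy$ has Alexander degree zero and is injective on $C\otimes_RB$. Hence $(C\otimes_RB)/(xy)$ is quasi-isomorphic to the mapping cone of $xy$ on $C\otimes_RB$, and so to the mapping cone of $xy$ on $C/(x,y)$. The latter map is zero. It follows that the homology of $(C\otimes_RB)/(xy)$ in Alexander grading $i$ consists of two copies of $\HFK(S^3,K,i)$. This homology is a summand of $H_*(\widehat A_i(K\#E))$.
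\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:knots}}

The two lemmas give the desired inequality up to an error factor, which we remove by the tensor power trick. Let $g$ be the genus of $K$, and put
$$D=\dim\HFK(S^3,K),\qquad\wt D=\dim\HFK(\Sigma_q(K),\wt K,\s_0),\qquad D_E=\dim\HFK(\Sigma_q(E),\wt E,\s_0).$$

Let $K_n$ be the connected sum of $n$ copies of $K$. The group $\HFK(S^3,K_n)$ has dimension $D^n$ and is supported in at most $2gn+1$ Alexander gradings. Choose a grading $i$ in which its dimension is at least $D^n/(2gn+1)$.

The lift of $J=K_n\#E$ is the connected sum of $n$ copies of $\wt K$ and one copy of $\wt E$. The invariant $\Spinc$ structure on $\Sigma_q(J)$ is the sum of the invariant structures on the summands. By the K\"unneth formula, $\dim\HFK(\Sigma_q(J),\wt J,\s_0)=\wt D^nD_E$. Lemma \ref{lem:box}, Lemma \ref{lem:hooks}, and inequality \eqref{eq:upper} give, in this order,
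$$\frac{2D^n}{2gn+1}\leq\dim H_*\big(\widehat A_i(J)\big)\leq\dim H_*\big(\widehat A_i(\wt J,\s_0)\big)\leq\wt D^nD_E.$$
Taking $n$-th roots and letting $n\to\infty$ yields $D\leq\wt D$. \qed

\section{The case of L-space knots}\label{sec:lspace}

For a knot $J$ whose exterior has first homology $\Z$, define
$$S_J(t)=\frac{\Delta_J(t)}{1-t}\in\Z[[t]].$$
We call a power series \emph{binary} if each of its coefficients is $0$ or $1$. Two binary series that are congruent modulo $p$ are equal. We will use this observation to turn the congruences coming from Theorem \ref{thm:MH} into the following identities.

\begin{restateC}
Let $K$ be an L-space knot. If $K$ has period $p$, then $\ol K$ is an $\F_p$-L-space knot and $\Delta_K(t)=\Delta_{\ol K}(t^p)\Delta_{T(p,\ell)}(t)$. If $K$ has free period $p$, then $\Delta_K=\Delta_{\ol K}$. In both cases, $\Delta_K$ is a product of cyclotomic polynomials.
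\end{restateC}

Our first lemma goes back to Ozsv\'ath and Szab\'o for knots in $S^3$ \cite{OS05}; for other manifolds, see \cite{Ras07,RR}. We include a proof because we need it over $\F_p$.

\begin{lemma}\label{lem:binary}
Let $J$ be a knot in a rational homology sphere $Y$, and suppose that its exterior has first homology $\Z$. If $Y_m(J)$ is an $\F$-L-space for all large $m$, then $S_J$ is binary. In particular, $\Delta_J(0)=1$.
\end{lemma}

\begin{proof}
Every $\xi\in\mathfrak S$ appears in Theorem \ref{thm:large}(b) once $m$ is large, so $H_*(A^+_\xi)\cong\mathcal T$ for all $\xi$. Consider the projections
$$A^+_\xi\xrightarrow{\ \varphi\ }A^+_{\xi+\mu}=C_\xi\{\max(i,j-1)\geq0\}\longrightarrow C_\xi\{\max(i,j)\geq1\}.$$
Multiplication by $U$ identifies the last complex with $A^+_\xi$. Under this identification, the composite is multiplication by $U$ on $A^+_\xi$.

It follows that $\varphi_*:\mathcal T\to\mathcal T$ is a nonzero map of $\F[U]$-modules, and so is surjective. It also follows that $\ker\varphi_*\subset\ker U$. The kernel of $\varphi$ is $D_\xi=C_\xi\{i<0,\ j=0\}$, and the long exact sequence shows that $H_*(D_\xi)\cong\ker\varphi_*$. This space has dimension at most one. It lies in even degree, because $A^+_\xi$ agrees with $CF^\infty(Y,G(\xi))$ in high degrees. Thus $\chi(D_\xi)\in\{0,1\}$.

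Filter $D_\xi$ by the index $i$. The piece with $i=-n$ is identified by $U^{-n}$ with $C_\xi\{i=0,\ j=n\}$, so
$$\chi(D_\xi)=\sum_{n\geq1}\chi\big(\HFK(Y,J,\xi+n\mu)\big).$$
By \eqref{eq:euler} and the symmetry of $\Delta_J$, we have the following equalities of Laurent series in $t^{-1}$:
$$\sum_\xi\chi(D_\xi)\,t^\xi\doteq\Delta_J(t)\,\frac{1-t^d}{1-t}\cdot\frac{t^{-d}}{1-t^{-d}}\doteq S_J(t^{-1}).$$
So one of $\pm S_J$ is binary. The coefficients of $S_J$ are eventually equal to $\Delta_J(1)=1$, which determines the sign. The constant term of $S_J$ is $\Delta_J(0)\neq0$, so it equals $1$.
\end{proof}

\begin{lemma}\label{lem:descend}
Let $K$ be an L-space knot with period $p$ or free period $p$. Then all sufficiently large surgeries on $\ol K$ are $\F_p$-L-spaces, and both $S_K$ and $S_{\ol K}$ are binary.
\end{lemma}

\begin{proof}
The action is free on an invariant neighborhood of $K$, and we may take it to be by translations on the boundary torus. The meridian $\mu$ of $K$ maps homeomorphically to the meridian $\ol\mu$ of $\ol K$. Choose a longitude $\ol\lambda$ of $\ol K$. Its preimage is a single longitude of $K$, say of slope $n$. The preimage of $m\ol\mu+\ol\lambda$ then has slope $n+pm$.

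By Lemma \ref{lem:extend}, the group $\Z/p$ acts on $S^3_{n+pm}(K)$, and the quotient is the filling of the exterior of $\ol K$ along $m\ol\mu+\ol\lambda$. For large $m$, the manifold $S^3_{n+pm}(K)$ is an $\F_p$-L-space. So is its quotient, by Corollary \ref{cor:quotients}. Lemma \ref{lem:binary} now applies to both $K$ and $\ol K$.
\end{proof}

The action in this proof fixes the core of the filling solid torus. So the branched case of Theorem \ref{thm:closed} is being used even when the symmetry of $K$ is free.

\subsection{Periodic knots}

Suppose that $K$ has period $p$. By Lemma \ref{lem:descend}, $\ol K$ is an $\F_p$-L-space knot, and $\Delta_K$ and $\Delta_{\ol K}$ have constant term $1$. The congruence in Theorem \ref{thm:MH}(a) therefore holds with no ambiguity of units. Dividing it by $1-t$ gives
$$S_K(t)\equiv S_{\ol K}(t)^p\,(1-t^\ell)^{p-1}\equiv S_{\ol K}(t^p)\,\big(1+t^\ell+\cdots+t^{(p-1)\ell}\big)\pmod p.$$
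The exponents $0,\ell,\ldots,(p-1)\ell$ are distinct modulo $p$, so the series on the right is binary. Since $S_K$ is also binary, the two series are equal. Multiplying by $1-t$, we find that
$$\Delta_K(t)=\Delta_{\ol K}(t^p)\,\frac{(1-t)(1-t^{p\ell})}{(1-t^p)(1-t^\ell)}=\Delta_{\ol K}(t^p)\,\Delta_{T(p,\ell)}(t).$$

Let $Z$ be the set of roots of $\Delta_{\ol K}$ that are not roots of unity. If $\alpha\in Z$, then $\Delta_K(\alpha)=0$, because $\Delta_{\ol K}$ divides $\Delta_K$. All roots of $\Delta_{T(p,\ell)}$ are roots of unity, so the formula above forces $\alpha^p\in Z$. Iterating, $Z$ contains the distinct numbers $\alpha,\alpha^p,\alpha^{p^2},\ldots$, which is impossible. Thus $Z$ is empty, and the formula shows that every root of $\Delta_K$ is a root of unity.

\subsection{Freely periodic knots}

Suppose that $K$ has free period $p$. Again $\Delta_K$ and $\Delta_{\ol K}$ have constant term $1$, so Theorem \ref{thm:MH}(b) is an equality:
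\begin{equation}\label{eq:hartley}
\Delta_K(t^p)=\prod_{\zeta^p=1}\Delta_{\ol K}(\zeta t).
\end{equation}
Let $\omega$ be a primitive $p$-th root of unity, and reduce modulo the ideal $(1-\omega)\subset\Z[\omega]$, whose residue field is $\F_p$. This gives
$$\Delta_K(t^p)\equiv\Delta_{\ol K}(t)^p\equiv\Delta_{\ol K}(t^p)\pmod p.$$
Hence the binary series $S_K$ and $S_{\ol K}$ are congruent modulo $p$. They are therefore equal, and $\Delta_K=\Delta_{\ol K}$.

Equation \eqref{eq:hartley} now shows that the roots of $\Delta_K$ form a finite set of nonzero numbers that is closed under $\alpha\mapsto\alpha^p$. Every element of such a set is a root of unity.

\subsection{Completing the proof of Theorem \ref{thm:lspace}}

The two identities have been proved above, and in both cases all roots of $\Delta_K$ are roots of unity. The polynomial $\Delta_K$ is symmetric and has constant term $1$, so it is monic. It is therefore a product of cyclotomic polynomials. \qed

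\begin{proof}[Proof of Corollary \ref{cor:symmetry}]
Since $K$ is hyperbolic, its symmetry group is finite and is realized by a smooth action on $(S^3,K)$. A nontrivial L-space knot has $\tau(K)=g(K)>0$ \cite{OS05}, so it is chiral. Hence every symmetry preserves the orientation of $S^3$.

Suppose that some nontrivial symmetry preserves the orientation of $K$. Then some symmetry $\rho$ of prime order does so. If $\rho$ fixed a point of $K$, it would fix all of $K$. This is excluded by the Smith conjecture \cite{MB}, because $K$ is knotted. So $\rho$ is a period or a free period, and Theorem \ref{thm:lspace} contradicts the hypothesis on $\Delta_K$.

The symmetry group therefore has order at most two. A nontrivial element reverses the orientation of $K$, and so is a strong inversion.
\end{proof}

\end{document}
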